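\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\dv}{div}
\newcommand{\M}{\mathcal M}
\newcommand{\Mo}{\mathcal M^{\circ}}
\newcommand{\E}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\A}{\mathscr A}
\newcommand{\g}{\mathfrak g}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}\smallskip}

\title{How Yang--Mills fields move among flat connections:\\ Brownian motion on the moduli space at weak coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

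\begin{document}
\maketitle

\begin{abstract}
We study the Langevin dynamics of two-dimensional $SU(N)$ Yang--Mills theory on a closed surface of positive genus. At weak coupling the Yang--Mills measure is known to converge to the symplectic volume on the moduli space of flat connections. We determine how the field moves on that space. If the lattice spacing and the coupling tend to zero, at arbitrary relative rates, then the stationary dynamics converges to Brownian motion for the K\"ahler metric of the moduli space. In genus at least two this holds for every smooth plaquette action. The limit depends on the complex structure of the surface, which the measure does not see.

Mathematically, this is a dimension reduction problem for a diffusion confined by a strong drift, in which the number of fast variables diverges and the limiting set is singular. We bound the Dirichlet form from above using smeared Wilson loops. The Poisson bracket on lattice gauge fields then turns this bound into a matching lower bound, and no estimate on the relaxation of the fast variables is needed.
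\end{abstract}

\section{Introduction}

In this paper we ask how a two-dimensional gauge field evolves when the coupling is weak. On a closed surface $\Sigma$, the Yang--Mills measure at coupling $T>0$ is formally proportional to $\exp(-\|F_A\|^2/2T)\,\mathcal DA$, where $F_A$ is the curvature of the connection $A$. Its Langevin dynamics, introduced by Parisi and Wu~\cite{PW}, is
\begin{equation}\label{eq:SYM}
\partial_tA=-\frac1T\,d_A^*F_A+\sqrt2\,\dot W,
\end{equation}
where $\dot W$ is a space-time white noise. As $T\to0$, the drift confines the field to the flat connections. Modulo gauge transformations these form a compact, finite-dimensional space $\M$. We show that the motion which remains is Brownian motion on $\M$.

The main difficulty is that~\eqref{eq:SYM} is a singular stochastic partial differential equation. We work with its lattice version, and all our estimates have to be uniform in the lattice spacing. Our main tool is an exact integration by parts formula that is valid on every lattice and at every coupling.

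\subsection{Motivation}

A change of time turns~\eqref{eq:SYM} into the Yang--Mills heat flow with noise of variance $2T$, observed at times of order $1/T$. On this timescale the curvature fluctuates rapidly, while the holonomies around the handles of $\Sigma$ change by an amount of order one. This raises three questions.
\begin{enumerate}[(1)]
\item Do the holonomies have a limiting dynamics? If so, do the fast fluctuations leave behind a drift, or alter the diffusivity?
\item Does the answer depend on the lattice action, or on the order in which the lattice spacing and the coupling are sent to zero?
\item What happens at the singular points of $\M$?
\end{enumerate}
Theorem~\ref{thm:main} answers all three for the stationary dynamics.
\begin{enumerate}[(i)]
\item \textbf{The limit.} Its generator is the Laplace--Beltrami operator of the $L^2$ metric on $\M$. There is no additional drift and no correction to the diffusivity.
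\item \textbf{Universality.} No relation between the two small parameters is needed. In genus at least two, the action is arbitrary and may vary from plaquette to plaquette. On the torus our assumptions include the Wilson and heat kernel actions.
\item \textbf{Singularities.} The limit never reaches them, so no boundary condition has to be chosen.
\end{enumerate}

\subsection{Related work}

The static problem has been studied extensively. Witten~\cite{Wit} related the weak coupling limit of the partition function to the symplectic volume of $\M$, which comes from the work of Atiyah and Bott~\cite{AB} and Goldman~\cite{Gol84}. Convergence of the holonomies was established by Forman~\cite{For}, Liu~\cite{Liu} and Sengupta~\cite{Sen95,Sen03}, and L\'evy and Norris~\cite{LN} proved a large deviation principle. Recently, Dang and Nohra~\cite{DN} obtained convergence of the random connection itself, answering a question of L\'evy. All of these results concern the law of the field at one time.

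The dynamics has mostly been studied at fixed coupling. Chandra, Chevyrev, Hairer and Shen~\cite{CCHS} constructed a Markov process from~\eqref{eq:SYM} on the torus. Chevyrev and Shen~\cite{CS} proved that it preserves the Yang--Mills measure and is the limit of a wide class of lattice dynamics. Bringmann, Cao, Hairer and Zhao~\cite{BCHZ} have since used the dynamics to construct the Yang--Mills--Higgs measure. For lattice dynamics at strong coupling, see Shen, Zhu and Zhu~\cite{SZZ}. To our knowledge, the weak coupling limit of the non-abelian dynamics had not been determined on any closed surface of positive genus, including the torus.

In fixed dimension, diffusions confined to a smooth manifold by a strong drift were analysed by Katzenberger~\cite{Kat} and by Funaki and Nagai~\cite{FN}. Their limits generally contain a drift generated by the noise. Those results could be applied on one fixed lattice, away from the singular points. They give no control when the lattice is refined.

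\subsection{Fast and slow directions}

The proof compares Dirichlet forms, and has three parts.
\begin{enumerate}[(i)]
\item \emph{Upper bound.} We extend a function on $\M$ to a function of lattice gauge fields whose gradient is almost a harmonic form. The extension is built from Wilson loops, averaged over their position.
\item \emph{Lower bound.} Here we need vector fields that are almost harmonic and whose divergence stays bounded as $T\to0$. We obtain them by rotating the gradients from~(i) through a right angle. The rotated fields are Hamiltonian, and their divergence is exactly zero.
\item \emph{Singular set.} The two bounds involve different Sobolev spaces on the smooth part of $\M$. We show that these spaces coincide.
\end{enumerate}
Behind~(ii) is the observation of Atiyah and Bott~\cite{AB} that curvature is a moment map. The lattice bracket that we use is the one of Goldman~\cite{Gol86} and Fock and Rosly~\cite{FR}, and it is well known that functions of the plaquette conjugacy classes are its Casimirs. Rotating an upper bound into a lower bound goes back to Keller's duality for planar conductors~\cite{Kel}. Our contribution is to combine these facts into a sharp bound on the Yang--Mills Dirichlet form.

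\medskip
\noindent\textbf{Structure of the paper:} Section~\ref{sec:model} defines the model and states the results. Section~\ref{sec:bracket} proves the integration by parts formula and describes the gradients of our observables. We study the equilibrium measure in Section~\ref{sec:static} and the dynamics in Section~\ref{sec:dyn}. Two geometric lemmas are proved in Section~\ref{sec:tech}.

\medskip
\noindent\textbf{Notation:} We fix $N\ge2$ and write $G=SU(N)$. Its Lie algebra $\g$ carries the inner product $\langle X,Y\rangle=-\tr(XY)$, and $|\cdot|$ is the Hilbert--Schmidt norm. Integrals over $G$ are taken with respect to the Haar probability measure. We set
\[
\sigma(x):=1-\tfrac1N\operatorname{Re}\tr x=\tfrac1{2N}|x-1|^2 .
\]
An irreducible representation $\lambda$ has dimension $d_\lambda$ and character $\chi_\lambda$. We write $\theta_\lambda:=\chi_\lambda/d_\lambda$ and $\hat q(\lambda):=\int q\,\theta_\lambda$. Weyl's dimension formula gives $\sum_\lambda d_\lambda^{-2}<\infty$. For $\g$-valued $1$-forms on $\Sigma$, let
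\[
\omega(\alpha,\beta):=\int_\Sigma\langle\alpha\wedge\beta\rangle,\qquad(\alpha,\beta):=\omega(\alpha,*\beta),\qquad\|\alpha\|^2:=(\alpha,\alpha).
\]
In particular, $|\omega(\alpha,\beta)|\le\|\alpha\|\,\|\beta\|$. Constants $C$ never depend on the lattice.

\section{Model description and main results}\label{sec:model}

\subsection{Lattice dynamics on a surface}

Let $\Sigma$ be a closed, connected, oriented surface of genus $g\ge1$, with a flat metric that has finitely many cone points. Let $\Sigma_0$ be the complement of the cone points. The metric makes $\Sigma$ a Riemann surface, and the norm of a $1$-form depends only on this conformal structure.

A \emph{mesh} is a decomposition of $\Sigma$ into embedded convex Euclidean polygons, called \emph{cells}, which are glued side to side. Every cone point is required to be a vertex. We consider a sequence of meshes, with vertex sets $V_n$, and put $m_n:=|V_n|$.

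\begin{assumption}[Meshes]\label{ass:mesh}
Every cell is inscribed in a circle whose centre lies in the interior of the cell. The largest diameter $\delta_n$ of a cell tends to zero.
\end{assumption}

The square grids on the torus are the basic example. Every compact Riemann surface of positive genus is also covered. Indeed, a holomorphic $1$-form defines a flat cone metric, such a metric admits an acute triangulation~\cite{BZ,Sar}, and each triangle can be cut into $n^2$ similar ones.

The gauge field lives on the dual graph, so its plaquettes correspond to the vertices $v\in V_n$. A \emph{link} $e=(P,P')$ is a crossing of a side from the cell $P$ into the cell $P'$. A configuration $U$ assigns an element $U_e\in G$ to each link, and $U_e^{-1}$ to its reversal. Gauge transformations act by $U_e\mapsto y_PU_ey_{P'}^{-1}$. For a path $\gamma$ in $\Sigma\setminus V_n$ with endpoints inside cells, the \emph{holonomy} $U(\gamma)$ is the ordered product of the $U_e$ along $\gamma$. It depends only on the homotopy class of $\gamma$ in $\Sigma\setminus V_n$. Let $U_v$ be the holonomy of a small circle around $v$.

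For each $v\in V_n$, let $q_v$ be a smooth, strictly positive probability density on $G$ that is invariant under conjugation and inversion. The lattice Yang--Mills measure is
\[
\mu_n(dU):=Z_n^{-1}W_n(U)\,dU,\qquad W_n(U):=\prod_{v\in V_n}q_v(U_v).
\]
We write $\E_n$ for expectation under $\mu_n$. The strength of the coupling is measured by
\[
\tau_n:=\sum_{v\in V_n}\int\sigma\,q_v .
\]

\begin{assumption}[Weak coupling]\label{ass:weak}
We have $\tau_n\to0$. If $g=1$, we assume in addition that all the $q_v$ equal one density $q$, depending on $n$, such that $\hat q(\lambda)>0$ for all $\lambda$ and $\int q^2\le(m_n/\tau_n)^{C_0}$ for some constant $C_0$.
\end{assumption}

For the standard examples, choose areas $A_v>0$ with sum one, all equal if $g=1$, and a coupling $T\in(0,1)$. The \emph{Wilson} weight is $q_v(x)\propto\exp(\operatorname{Re}\tr x/(TA_v))$. The \emph{heat kernel} weight is the density of Brownian motion on $G$ at time $TA_v$. Both have positive Fourier coefficients. In both cases $\int\sigma q_v$ is of order $TA_v$, and $\sup q_v\le C(TA_v)^{-\dim G/2}$. Hence Assumption~\ref{ass:weak} holds for large $n$ whenever $T=T_n\to0$.

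Let $\ell_s$ be the length of a side $s$, and let $r_{P,s}>0$ be its distance from the circumcentre of an adjacent cell $P$. If $s$ separates $P$ from $P'$, put $w_s:=(r_{P,s}+r_{P',s})/\ell_s$. On the square grid, $w_s=1$. Write $\nabla_s$ and $\Delta_s$ for the gradient and the Laplacian in the link variable that crosses $s$. The \emph{Langevin dynamics} is the diffusion with generator
\[
\mathcal L_n:=\sum_sw_s\big(\Delta_s+\langle\nabla_s\log W_n,\nabla_s\rangle\big).
\]
It is reversible for $\mu_n$ and commutes with gauge transformations. Its Dirichlet form is
\[
\En_n(F):=\E_n\Big[\sum_sw_s|\nabla_sF|^2\Big].
\]
The weights $w_s$ discretise the $L^2$ metric on connections, so this is the lattice form of~\eqref{eq:SYM}. We write $(U^n_t)_{t\ge0}$ for the dynamics started from $\mu_n$.

\subsection{Brownian motion on the moduli space}

By a \emph{polygon of size $L$} we mean a path made of at most $L$ shortest paths, none of which meets a cone point. Fix simple polygonal loops $a_1,b_1,\dots,a_g,b_g$ at a point $o$, which are otherwise disjoint and cut $\Sigma$ into the standard $4g$-gon. We call their union the \emph{bouquet}. We choose it to avoid every $V_n$, and we choose $o$ inside a cell of every mesh. Put
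\[
R:=\operatorname{Hom}(\pi_1(\Sigma,o),G)\subset G^{2g},\qquad\M:=R/G,
\]
where $G$ acts by conjugation. The points of $\M$ are the gauge classes of flat connections.

If $g\ge2$, let $R^\circ$ be the set of irreducible representations, and let $D:=(2g-2)(N^2-1)$. If $g=1$, let $R^\circ$ be the set of representations whose centraliser is a maximal torus, and let $D:=2(N-1)$. Set $\Mo:=R^\circ/G$ and $\mathcal S:=\M\setminus\Mo$. We use the following classical facts.
\begin{enumerate}[(a)]
\item The set $R^\circ$ is open in $R$ and is a submanifold of $G^{2g}$, and $\Mo$ is a manifold of dimension $D$. Its tangent space at the class of a flat connection $A$ is the first cohomology of $d_A$ on the adjoint bundle, which we represent by harmonic forms.
\item The pairing $\omega$ is a symplectic form on $\Mo$. The metric $(\cdot,\cdot)$ on harmonic forms is K\"ahler, with complex structure $*$. In particular, the Riemannian and symplectic volumes agree.
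\item The manifold $\Mo$ is connected, $\M$ has topological dimension $D$, and $\mathcal S$ has topological dimension at most $D-2$.
\end{enumerate}
For $g\ge2$, (a) and (b) are in~\cite{AB,Gol84}. Fact (c) holds because $\M$ is homeomorphic to an irreducible projective variety in which $\mathcal S$ is a proper subvariety~\cite{NS,Ses}. For $g=1$ all three are elementary. In that case $\M=(\mathbb T\times\mathbb T)/S_N$, where $\mathbb T$ is a maximal torus, and $\mathcal S$ is the image of finitely many subtori of codimension two.

The volume of $\Mo$ is finite (see Lemma~\ref{lem:cap}), and we let $\nu$ be its normalisation. Let $\En$ be the closure in $L^2(\nu)$ of the form $\int|\nabla f|^2d\nu$ on $C_c^\infty(\Mo)$. We denote by $(B_t)_{t\ge0}$ the associated diffusion, started from $\nu$. This is Brownian motion on $\Mo$, with the Laplace--Beltrami operator as generator.

Finally, let $\hol(U):=(U(a_1),U(b_1),\dots,U(b_g))\in G^{2g}$. Let $\rho_U$ be a point of $R$ nearest to $\hol(U)$. We choose it measurably, and in such a way that its class $\pi_n(U)\in\M$ is a gauge invariant function of $U$.

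\subsection{The weak coupling limit}

The gradient of an individual Wilson loop blows up as the mesh is refined, so we also introduce smeared observables. A \emph{small disc} is a closed Euclidean disc embedded in $\Sigma_0$ whose chords are shortest paths. Let $\Gamma$ be a finite oriented graph drawn in $\Sigma_0$, with crossings allowed, such that each edge $\gamma$ is a segment inside a small disc $O_\gamma$. Move the vertices to independent random positions. Each position has a smooth density, supported in a ball that lies inside the discs of all the incident edges. Denote the displaced segments by $\gamma^\zeta$, and expectation over the displacements by $\E_\zeta$.

Let $\phi$ be a smooth real function of one group element per edge, invariant under gauge transformations at the vertices of $\Gamma$. The corresponding \emph{observable} is
\begin{equation}\label{eq:obs}
\Phi(U):=\E_\zeta\Big[\phi\big((U(\gamma^\zeta))_{\gamma\in\Gamma}\big)\Big].
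\end{equation}
This is a smooth gauge invariant function on every mesh, and the same formula makes sense for smooth connections. Taking disjoint unions of graphs shows that the observables form an algebra $\A$.

For a flat connection, moving a vertex amounts to a gauge transformation. The smearing therefore has no effect, and $\Phi$ defines a continuous function $\bar\Phi$ on $\M$ that is smooth on $\Mo$.

\begin{theorem}\label{thm:main}
Suppose that Assumptions~\ref{ass:mesh} and~\ref{ass:weak} hold. The process $B$ is stationary and almost surely never reaches $\mathcal S$. Moreover, the following statements hold as $n\to\infty$.
\begin{enumerate}[(i)]
\item The finite-dimensional distributions of $(\pi_n(U^n_t))_{t\ge0}$ converge to those of $(B_t)_{t\ge0}$.
\item For polygonal loops $\gamma_1,\dots,\gamma_k$ at $o$ that avoid every $V_n$, the finite-dimensional distributions of $(\tr U^n_t(\gamma_i))_{i\le k}$ converge to those of $(\tr B_t(\gamma_i))_{i\le k}$.
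\item For $\Phi_1,\dots,\Phi_k\in\A$, the process $(\Phi_i(U^n_t))_{i\le k}$ converges in law in $C([0,\infty),\mathbb R^k)$ to $(\bar\Phi_i(B_t))_{i\le k}$.
\end{enumerate}
\end{theorem}

Since $\delta_n$ and $\tau_n$ are unrelated, we may take the continuum limit first.

\begin{corollary}\label{cor:cont}
Suppose that Assumption~\ref{ass:mesh} holds, and use the Wilson or heat kernel weights at coupling $T$. Fix $\Phi_1,\dots,\Phi_k\in\A$. For each $T$, the processes $(\Phi_i(U^n_t))_{i\le k}$, $n\ge1$, are tight in $C([0,\infty),\mathbb R^k)$. If $Y^T$ is any limit point as $n\to\infty$, then $Y^T$ converges in law to $(\bar\Phi_i(B_t))_{i\le k}$ as $T\to0$.
\end{corollary}

On the torus the limit can be computed. The next result shows the effect of the conformal structure, which does not enter $\mu_n$ at all.

\begin{corollary}\label{cor:torus}
Let $\Sigma$ be the rectangular torus with sides $\ell_1$ and $\ell_2$, with the $n\times n$ grid and the Wilson weight at coupling $T_n\to0$. Let $a$ be a straight loop of length $\ell_1$ in the first direction, avoiding all the vertices. Then, for every $t\ge0$,
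\[
\lim_{n\to\infty}\E\Big[\overline{\tr U^n_0(a)}\;\tr U^n_t(a)\Big]=N\exp\Big(-\Big(1-\frac1N\Big)\frac{\ell_1}{\ell_2}\,t\Big).
\]
\end{corollary}

\begin{remark}
Our results concern the stationary dynamics. We do not treat deterministic initial conditions, and we do not prove that the spectral gap of $\mathcal L_n$ converges. Corollary~\ref{cor:cont} applies to every continuum limit point, so it does not require us to identify the limit at fixed $T$. For that question on the torus, see~\cite{CS}.
\end{remark}

\section{Dimension reduction through the Poisson bracket}\label{sec:bracket}

\subsection{Integration by parts on the lattice}

We first represent the gradient of a gauge invariant function as a $1$-form on $\Sigma$. Cut each cell into triangles along a fixed set of diagonals. Let $P$ be a cell with sides $s_1,\dots,s_k$, listed and oriented anticlockwise. Given $p_1,\dots,p_k\in\g$ with sum zero, let $u:P\to\g$ be affine on each triangle and increase by $p_i$ along $s_i$. This determines $u$ up to a constant. The first identity below is the cotangent formula~\cite{Duf}.

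\begin{lemma}\label{lem:cell}
If $u$ and $u'$ are built from $(p_i)$ and $(p_i')$, then
\begin{align}
\int_P|du|^2&=\sum_i\frac{r_{P,s_i}}{\ell_{s_i}}\,|p_i|^2,\label{eq:cot}\\
\int_P\langle du\wedge du'\rangle&=\oint_{\partial P}\langle u,du'\rangle=\frac12\sum_{i<j}\big(\langle p_i,p'_j\rangle-\langle p_j,p'_i\rangle\big).\label{eq:area}
\end{align}
\end{lemma}

\begin{proof}
On a triangle, $\int|du|^2$ is the sum over its sides of the squared increment of $u$ times half the cotangent of the opposite angle. Since $P$ is inscribed in a circle, the two angles opposite a diagonal add up to $\pi$, and their contributions cancel. Half the cotangent of an inscribed angle opposite $s_i$ equals $r_{P,s_i}/\ell_{s_i}$. This proves~\eqref{eq:cot}.

The first equality in~\eqref{eq:area} is Stokes' theorem. The boundary integral equals $\sum_{i<j}\langle p_i,p_j'\rangle+\frac12\sum_j\langle p_j,p_j'\rangle$. Subtracting $\frac12\langle\sum_ip_i,\sum_jp_j'\rangle=0$ gives the second equality.
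\end{proof}

Let $F$ be smooth and gauge invariant, and let $e=(P,P')$ cross the side $s$. Define $p_{P,s}(F)\in\g$ by requiring that $\langle p_{P,s}(F),X\rangle$ be the derivative of $F$ at $t=0$ under $U_e\mapsto e^{tX}U_e$. Then
\begin{equation}\label{eq:p}
p_{P',s}(F)=-\Ad(U_e^{-1})\,p_{P,s}(F),\qquad\sum_{s\subset\partial P}p_{P,s}(F)=0,
\end{equation}
where the second identity is gauge invariance. Let $\xi^n_F=\xi_F^n(U)$ be the $1$-form that equals $du$ on each cell $P$, where $u$ is built from the $p_{P,s}(F)$. By~\eqref{eq:cot} and~\eqref{eq:p},
\begin{equation}\label{eq:energy}
\sum_sw_s|\nabla_sF|^2=\|\xi_F^n\|^2 .
\end{equation}
We define
\[
\{F,F'\}_n:=\omega(\xi^n_F,\xi^n_{F'}).
\]
By~\eqref{eq:area}, this is the Fock--Rosly bracket of gauge invariant functions. It is a derivation in each argument.

\begin{proposition}\label{prop:ibp}
For all smooth gauge invariant $F$ and $F'$, we have $\E_n[\{F,F'\}_n]=0$.
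\end{proposition}

\begin{proof}
\step{Step (i): Haar measure.}

Distinct sides of a cell carry distinct link variables, so the corresponding derivatives commute. Each of them is antisymmetric for Haar measure. Hence $\int\langle p_{P,s_i}(F),p_{P,s_j}(F')\rangle\,dU$ is symmetric in $i$ and $j$. By~\eqref{eq:area}, $\int\{F,F'\}_n\,dU=0$.

\step{Step (ii): Plaquette weights.}

Let $Q(U):=q_v(U_v)$. We claim that $\{F,Q\}_n=0$. List the cells around $v$ anticlockwise as $P_1,P_2,\dots$, with cyclic indices, and let $e_i=(P_i,P_{i+1})$ cross the side $s_i$. Put $c_i:=p_{P_i,s_i}(Q)$. Since $q_v$ is invariant under conjugation,
\[
c_{i+1}=\Ad(U_{e_i}^{-1})\,c_i,\qquad p_{P_i,s_{i-1}}(Q)=-c_i .
\]
All the other components of the gradient of $Q$ vanish. Along $\partial P_i$, the side $s_i$ ends at $v$ and the side $s_{i-1}$ starts there. The boundary integral in~\eqref{eq:area} therefore gives
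\[
\{F,Q\}_n=-\frac12\sum_i\big\langle p_{P_i,s_i}(F)+p_{P_i,s_{i-1}}(F),\,c_i\big\rangle .
\]
By~\eqref{eq:p}, the two terms that involve a given side cancel. This proves the claim.

It follows that $W_n\{F,F'\}_n=\{F,W_nF'\}_n$, and Step~(i) completes the proof.
\end{proof}

Let $H_j$ and $K_j$ be finitely many smooth gauge invariant functions. Applying Proposition~\ref{prop:ibp} to $H_j$ and $FK_j$ gives
\[
\E_n\Big[F\sum_j\{H_j,K_j\}_n\Big]=-\E_n\Big[\omega\Big(\sum_jK_j\xi^n_{H_j},\,\xi^n_F\Big)\Big].
\]
By~\eqref{eq:energy} and the Cauchy--Schwarz inequality, we obtain our basic estimate:
\begin{equation}\label{eq:key}
\Big|\E_n\Big[F\sum_j\{H_j,K_j\}_n\Big]\Big|\le\En_n(F)^{1/2}\;\E_n\Big[\Big\|\sum_jK_j\xi^n_{H_j}\Big\|^2\Big]^{1/2}.
\end{equation}
By density, it holds for every gauge invariant $F$ in the domain of $\En_n$.

\subsection{Gradients of observables}

Fix $\Phi\in\A$ as in~\eqref{eq:obs}. If the endpoints of $\gamma^\zeta$ have densities $f_0$ and $f_1$, define a vector field on $O_\gamma$ by
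\[
j_\gamma(x):=\int_0^1\!\!\int_{\mathbb R^2}z\,f_0(x-tz)\,f_1(x+(1-t)z)\,dz\,dt .
\]
It is smooth and compactly supported, and $\E_\zeta\int_{\gamma^\zeta}\alpha=\int\alpha(j_\gamma)\,dx$ for every $1$-form $\alpha$. By a change of variables, the expected signed number of crossings of a side $s$ by $\gamma^\zeta$ is the flux of $j_\gamma$ through $s$. The same computation with $|z|$ in place of $z$ shows that
\begin{equation}\label{eq:cross}
\E_\zeta\big[\#(\gamma^\zeta\cap s)\big]\le C\ell_s .
\end{equation}

For $x\in\gamma^\zeta$, define the \emph{charge} $c_\gamma(x)\in\g$ by requiring that $\langle c_\gamma(x),X\rangle$ be the derivative of $\phi$ when $e^{tX}$ is inserted into the holonomy of $\gamma^\zeta$ at $x$. The charge is a bounded Lipschitz function of the holonomies of the edges and of the part of $\gamma^\zeta$ before $x$. On the lattice,
\begin{equation}\label{eq:pPhi}
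p_{P,s}(\Phi)=\E_\zeta\Big[\sum_\gamma\sum_{x\in\gamma^\zeta\cap s}\pm\,c_\gamma(x)\Big],
\end{equation}
where the charge is read on the side of $P$, and the sign is positive when $\gamma^\zeta$ leaves $P$. By~\eqref{eq:cross}, \eqref{eq:cot} and the identity $\sum_sr_{P,s}\ell_s=2\,\mathrm{area}(P)$,
\begin{equation}\label{eq:bound}
|p_{P,s}(\Phi)|\le C\ell_s,\qquad\|\xi^n_\Phi\|\le C,
\end{equation}
for every mesh and every configuration.

For a flat connection $A$, the charge is a parallel section of the adjoint bundle over $O_\gamma$ and does not depend on $\zeta$. Define the smooth $1$-form
\[
\xi_\Phi=\xi_\Phi(A):=\sum_\gamma c_\gamma\otimes\iota_{j_\gamma}(\mathrm{area}).
\]
The derivative of $\Phi$ at $A$ in the direction $\alpha$ is $\omega(\alpha,\xi_\Phi)$. It vanishes when $\alpha$ is $d_A$-exact, by gauge invariance, so $d_A\xi_\Phi=0$. The charges depend continuously on the monodromy. Hence $(\xi_\Phi,\xi_\Psi)$ and $\omega(\xi_\Phi,\xi_\Psi)$ are continuous functions on $\M$, for all $\Phi,\Psi\in\A$.

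On $\Mo$, define Hamiltonian vector fields by $df=\omega(\cdot,X_f)$, and put $\{f,h\}:=\omega(X_f,X_h)=dh(X_f)$. Then $X_f=*\nabla f$. By the preceding paragraph, the harmonic part of $\xi_\Phi$ is $X_{\bar\Phi}$. Write $\xi_\Phi^\perp$ for its exact part. On $\Mo$ we then have
\begin{equation}\label{eq:hodge}
\xi_\Phi=X_{\bar\Phi}+\xi_\Phi^\perp,\qquad\|\xi_\Phi\|^2=|\nabla\bar\Phi|^2+\|\xi_\Phi^\perp\|^2,\qquad\omega(\xi_\Phi,\xi_\Psi)=\{\bar\Phi,\bar\Psi\}.
\end{equation}

The following two lemmas do not involve the lattice. We prove them in Section~\ref{sec:tech}.

\begin{lemma}\label{lem:harm}
For every $f\in C_c^\infty(\Mo)$ and $\varepsilon>0$, there exists $\Phi\in\A$ such that $\bar\Phi=f$ and $\|\xi_\Phi^\perp\|\le\varepsilon$ everywhere on $\Mo$.
\end{lemma}

\begin{lemma}\label{lem:cap}
The manifold $\Mo$ has finite volume. The domain of $\En$ consists of all $f\in L^2(\nu)$ whose distributional gradient on $\Mo$ is square integrable.
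\end{lemma}

\section{Analysis of the equilibrium measure}\label{sec:static}

Assumptions~\ref{ass:mesh} and~\ref{ass:weak} are in force throughout this section. For $S\subset V_n$, let $q_S$ be the convolution of the $q_v$ with $v\in S$, so that $\hat q_S=\prod_{v\in S}\hat q_v$.

We recall the standard formulae of the theory (see~\cite{Wit,Lev}). The law of $\hol(U)$ has density
\begin{equation}\label{eq:dens}
Z_n^{-1}q_{V_n}\Big(\prod_{i=1}^g[x_i,y_i]\Big),\qquad Z_n=\sum_\lambda d_\lambda^{2-2g}\,\hat q_{V_n}(\lambda),
\end{equation}
at the point $(x_1,y_1,\dots,x_g,y_g)$. Let $O$ be a closed topological disc whose boundary avoids $V_n$, and suppose that $S=O\cap V_n$ is not empty. Then, for every smooth class function $f$,
\begin{equation}\label{eq:disc}
\E_n\big[f(U(\partial O))\big]=Z_n^{-1}\sum_\lambda d_\lambda^{2-2g}\,\hat q_{V_n\setminus S}(\lambda)\int f\,\theta_\lambda\,q_S .
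\end{equation}
Both formulae follow by choosing a free basis of $\pi_1(\Sigma\setminus V_n)$ made of handle loops and loops around all but one of the vertices. Under Haar measure, the holonomies of a free basis are independent and uniform. One then uses the identities
\[
\int\chi_\lambda(xyx^{-1}y^{-1})\,dy=d_\lambda^{-1}|\chi_\lambda(x)|^2,\qquad\iint\theta_\lambda([x,y])\,dx\,dy=d_\lambda^{-2}.
\]

\subsection{Concentration on flat connections}

\begin{lemma}\label{lem:disc}
We have $\sup_O\E_n[\sigma(U(\partial O))]\to0$, where the supremum is over all closed topological discs whose boundary avoids $V_n$.
\end{lemma}

\begin{proof}
We may assume that $S=O\cap V_n$ is not empty and that $\tau_n<1$.

\step{Case (i): $g\ge2$.}

We have $\int\sigma q_S=1-\prod_{v\in S}(1-\int\sigma q_v)\le\tau_n$. In particular, $q_{V_n}$ converges weakly to the point mass at $1$. By dominated convergence,
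\begin{equation}\label{eq:Z}
Z_n\to\sum_\lambda d_\lambda^{2-2g}\in[1,\infty).
\end{equation}
Since $|\theta_\lambda|\le1$, formula~\eqref{eq:disc} gives $\E_n[\sigma(U(\partial O))]\le C\tau_n$ for large $n$.

\step{Case (ii): $g=1$.}

Write $m=m_n$ and $z_k:=\sum_\lambda\hat q(\lambda)^k\ge1$, so that $Z_n=z_m$. Decomposing tensor products gives $(1-\sigma)\theta_\lambda=\sum_{\lambda'}\Pi(\lambda,\lambda')\theta_{\lambda'}$ for a stochastic matrix $\Pi$. If $|S|=j$, then~\eqref{eq:disc} becomes
\[
1-\E_n[\sigma(U(\partial O))]=\sum_{\lambda,\lambda'}\frac{\hat q(\lambda)^m\,\Pi(\lambda,\lambda')}{z_m}\Big(\frac{\hat q(\lambda')}{\hat q(\lambda)}\Big)^j .
\]
The right-hand side is the $j$th moment of a positive random variable. By~\eqref{eq:disc} with $j=1$, its first moment is at least $1-(\tau_n/m)\,z_{m-1}/z_m$. Jensen's inequality and Bernoulli's inequality therefore give
\[
\E_n[\sigma(U(\partial O))]\le\tau_n\,z_{m-1}/z_m .
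\]
By H\"older's inequality, $z_{m-1}\le z_2^{1/(m-2)}z_m$. By Plancherel's theorem, $z_2\le\int q^2\le(m/\tau_n)^{C_0}$. The expectation is thus at most $m^{C_0/(m-2)}\tau_n^{1-C_0/(m-2)}$. This tends to zero because $m_n\to\infty$ and $\tau_n\to0$.
\end{proof}

\begin{lemma}\label{lem:loops}
For every $L$, we have $\sup_\gamma\E_n|U(\gamma)-\rho_U(\gamma)|\to0$, where the supremum is over all polygonal loops at $o$ of size $L$ that avoid $V_n$.
\end{lemma}

\begin{proof}
The loop $\prod_i[a_i,b_i]$ is freely homotopic in $\Sigma\setminus V_n$ to the boundary of a disc. By Lemma~\ref{lem:disc}, its holonomy tends to $1$ in probability. Compactness of $G^{2g}$ then gives
\begin{equation}\label{eq:near}
\E_n|\hol(U)-\rho_U|\to0 .
\end{equation}

Two shortest paths that avoid the cone points meet in at most two connected sets, since otherwise one could form a shortest path with a corner. The union of $\gamma$ and the bouquet is therefore a connected embedded graph with a bounded number of edges. Its faces are open discs, and $\gamma$ is a walk on it with a bounded number of steps. Here and below, the bounds depend only on $L$.

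There are finitely many combinatorial types of such an embedded graph with such a walk. Hence there is a word $\mathsf w$ of bounded length in the $a_i$ and $b_i$ such that, in the fundamental group of the graph, $\gamma\mathsf w^{-1}$ is a product of a bounded number of conjugates of face boundaries. Each face boundary is freely homotopic in $\Sigma\setminus V_n$ to the boundary of a closed disc inside the face. The distance on $G$ is bi-invariant, so Lemma~\ref{lem:disc} gives $\E_n|U(\gamma)-U(\mathsf w)|\to0$ uniformly in $\gamma$. Since $\rho_U(\gamma)=\rho_U(\mathsf w)$, the result follows from~\eqref{eq:near}.
\end{proof}

We can now compare gradients on the lattice with gradients at flat connections.

\begin{lemma}\label{lem:cons}
For $\Phi,\Psi\in\A$, the following functions are uniformly bounded and tend to zero in $\mu_n$-probability:
\[
\Phi-\bar\Phi\circ\pi_n,\qquad(\xi^n_\Phi,\xi^n_\Psi)-(\xi_\Phi,\xi_\Psi)\circ\pi_n,\qquad\{\Phi,\Psi\}_n-\omega(\xi_\Phi,\xi_\Psi)\circ\pi_n .
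\]
\end{lemma}

\begin{proof}
Boundedness follows from~\eqref{eq:bound}.

\step{Step (i): A flat configuration close to $U$.}

For each cell $P$, choose a path $\eta_P$ in $\Sigma\setminus V_n$ from $o$ to an interior point of $P$. For the cells that meet one of the discs $O_\gamma$ of $\Phi$ or $\Psi$, we take $\eta_P$ to be a polygon of size bounded independently of $n$. For a path $\eta$ from a point of $P$ to a point of $P'$, let $\hat\eta$ be the loop $\eta_P\,\eta\,\eta_{P'}^{-1}$, with the pieces joined by segments inside $P$ and $P'$. Define a configuration $U^\flat$ by
\[
U^\flat(\eta):=U(\eta_P)^{-1}\,\rho_U(\hat\eta)\,U(\eta_{P'}).
\]
All its plaquette holonomies equal $1$. Gluing trivial bundles over the cells by the constant maps $U_e^\flat$ thus gives a flat connection in the class $\pi_n(U)$. Moreover,
\[
|U(\eta)-U^\flat(\eta)|=|U(\hat\eta)-\rho_U(\hat\eta)|.
\]
By Lemma~\ref{lem:loops}, the expectation of this quantity tends to zero, uniformly over all the edges and parts of edges that occur in~\eqref{eq:obs} and~\eqref{eq:pPhi}. Since $\Phi(U^\flat)=\bar\Phi(\pi_n(U))$, this proves the first statement.

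By Fubini's theorem and~\eqref{eq:cross}, we also obtain
\[
\E_n\big|p_{P,s}(\Phi)(U)-p_{P,s}(\Phi)(U^\flat)\big|\le o(1)\,\ell_s,
\]
uniformly in $P$ and $s$. Together with~\eqref{eq:bound} and~\eqref{eq:cot}, this yields
\begin{equation}\label{eq:c1}
\E_n\|\xi^n_\Phi(U)-\xi^n_\Phi(U^\flat)\|^2\le o(1)\sum_{P,s}r_{P,s}\ell_s=o(1).
\end{equation}

\step{Step (ii): Consistency for flat configurations.}

For $U^\flat$, formula~\eqref{eq:pPhi} reads $p_{P,s}(\Phi)=\int_s\xi_\Phi$, where $\xi_\Phi$ is written in the frame of $P$. In that frame, $\xi_\Phi$ is within $C\delta_n$ of a constant form $\xi_0$ on $P$, uniformly over all flat connections. The increments $\int_s\xi_0$ produce an affine function $u$ with $du=\xi_0$. The remaining increments sum to zero and are bounded by $C\delta_n\ell_s$. By~\eqref{eq:cot},
\begin{equation}\label{eq:c2}
\|\xi^n_\Phi(U^\flat)-\xi_\Phi(U^\flat)\|\le C\delta_n .
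\end{equation}
The last two statements follow from~\eqref{eq:c1} and~\eqref{eq:c2}, applied to $\Phi$ and to $\Psi$.
\end{proof}

\subsection{Identification of the limiting measure}

Let $\nu_n$ be the law of $\pi_n(U)$ under $\mu_n$. For the heat kernel action, the next result is the classical theorem of~\cite{For,Liu,Sen95,Sen03}. We give a proof that covers all our actions.

\begin{proposition}\label{prop:static}
The measures $\nu_n$ converge weakly to $\nu$.
\end{proposition}

\begin{proof}
Let $\nu'$ be a limit point. By~\eqref{eq:near}, we may assume that $\hol(U)$ converges in law along the same subsequence to a random element $\rho$ of $R$, whose class has law $\nu'$.

\step{Step (i): The singular set carries no mass.}

Suppose first that $g=1$. By~\eqref{eq:dens}, $U(a_1)$ has density $Z_n^{-1}\sum_\lambda\hat q_{V_n}(\lambda)|\chi_\lambda|^2$. This is a convex combination of the functions $|\chi_\lambda|^2$. By Weyl's character and integration formulae, the eigenvalues of $U(a_1)$ therefore have density at most $N!$ on $\mathbb T$. So $\rho(a_1)$ almost surely has distinct eigenvalues, and $\rho\in R^\circ$.

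Suppose now that $g\ge2$. By~\eqref{eq:dens}, the pair $(U(a_1),U(b_1))$ has density $Z_n^{-1}\psi_n([x,y])$, where
\[
\psi_n:=\sum_\lambda d_\lambda^{3-2g}\,\hat q_{V_n}(\lambda)\,\chi_\lambda,\qquad\int\psi_n^2\le\sum_\lambda d_\lambda^{-2}.
\]
Under Haar measure, the commutator has density $\kappa:=\sum_\lambda d_\lambda^{-1}\chi_\lambda\in L^2(G)$. For a Borel set $E\subset G^2$ of Haar measure $|E|$, let $\kappa_E\le\kappa$ be the density of the image of Haar measure restricted to $E$. By~\eqref{eq:Z} and the Cauchy--Schwarz inequality, for large $n$ and every $J>0$,
\[
\mu_n\big((U(a_1),U(b_1))\in E\big)^2\le C\int\kappa_E^2\le C\Big(J|E|+\int_{\{\kappa>J\}}\kappa^2\Big).
\]
Hence $(\rho(a_1),\rho(b_1))$ has an absolutely continuous law. The reducible pairs form a proper algebraic subset of $G^2$, so again $\rho\in R^\circ$ almost surely.

\step{Step (ii): Invariance under Hamiltonian flows.}

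Let $h,k\in C_c^\infty(\Mo)$. By Lemma~\ref{lem:harm}, there are $H,K\in\A$ with $\bar H=h$ and $\bar K=k$. Proposition~\ref{prop:ibp}, Lemma~\ref{lem:cons} and~\eqref{eq:hodge} give $\int\{h,k\}\,d\nu'=0$.

Take $k$ supported in a Darboux chart, and let $h$ agree with a coordinate function near the support of $k$. We see that all the distributional derivatives of $\nu'$ vanish in the chart. Thus $\nu'$ is locally a constant multiple of the symplectic volume. Since $\Mo$ is connected and $\nu'(\Mo)=1$, we conclude that $\nu'=\nu$.
\end{proof}

\section{Analysis of the dynamics}\label{sec:dyn}

Let $\mathcal H_n$ be the gauge invariant subspace of $L^2(\mu_n)$, and let $\mathcal H:=L^2(\nu)$. We regard $\En_n$ and $\En$ as closed forms on these spaces, equal to $+\infty$ outside their domains. By Proposition~\ref{prop:static}, the maps $f\mapsto f\circ\pi_n$ on $C_c(\Mo)$ asymptotically preserve norms. Hence $\mathcal H_n$ converges to $\mathcal H$ in the sense of Kuwae and Shioya~\cite{KS}.

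Recall that $F_n\to f$ \emph{strongly} if there are $f_k\in C_c(\Mo)$ with $f_k\to f$ in $\mathcal H$ and
\[
\lim_{k\to\infty}\limsup_{n\to\infty}\E_n\big[(F_n-f_k\circ\pi_n)^2\big]=0 .
\]
The convergence is \emph{weak} if $\E_n[F_nF_n']\to\int ff'\,d\nu$ whenever $F_n'\to f'$ strongly. Since $\nu(\mathcal S)=0$, we have $f\circ\pi_n\to f$ strongly for every $f\in C(\M)$. Multiplication by such a function preserves strong convergence. Lemma~\ref{lem:cons} and~\eqref{eq:hodge} show that, for $\Phi,\Psi\in\A$,
\begin{equation}\label{eq:strong}
\Phi\to\bar\Phi\quad\text{and}\quad\{\Phi,\Psi\}_n\to\{\bar\Phi,\bar\Psi\}\qquad\text{strongly.}
\end{equation}

\begin{proposition}\label{prop:mosco}
The forms $\En_n$ converge to $\En$ in the sense of Mosco. That is:
\begin{enumerate}[(i)]
\item if $F_n\to f$ weakly, then $\En(f)\le\liminf_n\En_n(F_n)$;
\item for every $f\in\mathcal H$, there exist $F_n\to f$ strongly with $\limsup_n\En_n(F_n)\le\En(f)$.
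\end{enumerate}
\end{proposition}

\begin{proof}
\step{Proof of assertion (i).}

We may assume that $I:=\liminf_n\En_n(F_n)$ is finite. Let $X$ be a smooth, compactly supported vector field on $\Mo$. Using charts and a partition of unity, write it as a finite sum $X=\sum_jk_jX_{h_j}$, with $h_j,k_j\in C_c^\infty(\Mo)$. Hamiltonian vector fields preserve $\nu$, so $\dv X=\sum_j\{h_j,k_j\}$.

Fix $\varepsilon>0$. By Lemma~\ref{lem:harm}, there are $H_j,K_j\in\A$ with $\bar H_j=h_j$, $\bar K_j=k_j$ and $\|\xi^\perp_{H_j}\|\le\varepsilon$. We let $n\to\infty$ in~\eqref{eq:key}, with $F=F_n$. By~\eqref{eq:strong}, the left-hand side converges to $|\int f\dv X\,d\nu|$. By Lemma~\ref{lem:cons} and Proposition~\ref{prop:static},
\[
\E_n\Big[\Big\|\sum_jK_j\xi^n_{H_j}\Big\|^2\Big]\to\int\Big\|\sum_jk_j\xi_{H_j}\Big\|^2d\nu=\int\Big\|X+\sum_jk_j\xi^\perp_{H_j}\Big\|^2d\nu .
\]
It follows that
\[
\Big|\int f\dv X\,d\nu\Big|\le I^{1/2}\Big(\|X\|_{L^2(\nu)}+\varepsilon\sum_j\sup|k_j|\Big).
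\]
Now let $\varepsilon\to0$. Since $X$ was arbitrary, $f$ has a distributional gradient with $\int|\nabla f|^2d\nu\le I$. By Lemma~\ref{lem:cap}, $f$ belongs to the domain of $\En$, and $\En(f)\le I$.

\step{Proof of assertion (ii).}

Let $f\in C_c^\infty(\Mo)$ and $\varepsilon>0$, and take $\Phi$ from Lemma~\ref{lem:harm}. Then $\Phi\to f$ strongly. By~\eqref{eq:energy}, Lemma~\ref{lem:cons} and~\eqref{eq:hodge},
\[
\En_n(\Phi)\to\int\|\xi_\Phi\|^2d\nu\le\En(f)+\varepsilon^2 .
\]
Since $C_c^\infty(\Mo)$ is a core for $\En$, a diagonal argument gives the assertion for every $f$ in the domain. For any other $f$, every strongly convergent sequence will do.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:cap}, the constant function $1$ lies in the domain of $\En$ and has zero energy. The semigroup $(P_t)$ of $B$ therefore fixes it. Hence $B$ never leaves $\Mo$, and $\nu$ is stationary.

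Let $P^n_t:=e^{t\mathcal L_n}$, acting on $\mathcal H_n$. By~\cite[Theorem~2.4]{KS}, Mosco convergence implies that $P^n_tF_n\to P_tf$ strongly whenever $F_n\to f$ strongly. Given $f_0,\dots,f_k\in C(\M)$ and $t_0<\dots<t_k$, we alternate this fact with multiplication by the functions $f_i\circ\pi_n$. The Markov property then gives
\[
\E\Big[\prod_if_i\big(\pi_n(U^n_{t_i})\big)\Big]\to\int f_0\,P_{t_1-t_0}\big(f_1\cdots P_{t_k-t_{k-1}}f_k\big)\,d\nu .
\]
This proves~(i). Assertion~(ii) follows from~(i), Lemma~\ref{lem:loops} and stationarity. In the same way, Lemma~\ref{lem:cons} gives convergence of the finite-dimensional distributions in~(iii).

It remains to prove tightness. We use the decomposition of Lyons and Zheng~\cite{LZ}. By reversibility, the increment $\Phi(U^n_t)-\Phi(U^n_s)$ is half the difference of two martingale increments, one for the process and one for its time reversal. Each has quadratic variation $2\int_s^t\|\xi^n_\Phi(U^n_{t'})\|^2dt'$. By~\eqref{eq:bound} and the Burkholder--Davis--Gundy inequality,
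\begin{equation}\label{eq:tight}
\E\big|\Phi(U^n_t)-\Phi(U^n_s)\big|^4\le C|t-s|^2 .
\end{equation}
Kolmogorov's criterion completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cont}]
The estimate~\eqref{eq:tight} holds for any weights, which gives tightness at fixed $T$. Let $T_j\to0$, and fix a metric for weak convergence. Choose $n_j\uparrow\infty$ such that the law of the lattice process on the mesh $n_j$ at coupling $T_j$ is within $1/j$ of the law of $Y^{T_j}$. Theorem~\ref{thm:main}(iii) applies along this sequence.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:torus}]
Represent a flat connection by a constant diagonal form, and write its holonomy along $a$ as $\operatorname{diag}(e^{i\vartheta_1},\dots,e^{i\vartheta_N})$, with $\sum_j\vartheta_j=0$. In these coordinates the $L^2$ metric is $(\ell_2/\ell_1)\sum_jd\vartheta_j^2$, plus an orthogonal term for the second direction. So $\sum_je^{i\vartheta_j}$ is an eigenfunction of the Laplacian, with eigenvalue $-(1-1/N)\ell_1/\ell_2$. Under $\nu$ the holonomy is uniform on $\mathbb T$, up to permutation, so the squared norm of this eigenfunction is $N$. Now apply Theorem~\ref{thm:main}(ii).
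\end{proof}

\section{Proof of technical and auxiliary results}\label{sec:tech}

\subsection{Proof of Lemma~\ref{lem:harm}}

\step{Step (i): A first extension.}

Lift $f$ to $R^\circ$. By fact~(a), the lift extends to a smooth function on $G^{2g}$ whose support does not meet $R\setminus R^\circ$. Averaging over $G$ makes the extension invariant. Apply it to the holonomies of the bouquet, subdivided into short edges. This gives $\Phi_0\in\A$ with $\bar\Phi_0=f$. Moreover, $\xi_{\Phi_0}=0$ outside a compact set $\mathcal K\subset\Mo$.

\step{Step (ii): Correction at one point.}

Fix a flat connection $A$ with monodromy $\rho\in R^\circ$. We claim that $\xi^\perp_{\Phi_0}(A)$ is an $L^2$ limit of forms $\xi_\Psi(A)$, with $\Psi\in\A$ and $\bar\Psi=0$.

The centraliser of $\rho$ acts on the adjoint bundle by parallel automorphisms. Let $\mathcal V$ be the flat subbundle of fixed vectors. It is the whole bundle if $g\ge2$. Gauge invariance shows that $\xi_{\Phi_0}(A)$ takes values in $\mathcal V$, so $\xi^\perp_{\Phi_0}(A)=d_A\psi$ for a smooth section $\psi$ of $\mathcal V$.

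Cutting $\psi$ off logarithmically at the cone points changes $d_A\psi$ by an arbitrarily small amount in $L^2$. After using a partition of unity, it therefore suffices to approximate forms $d\chi\otimes\mathsf v$. Here $\chi$ is a smooth real function supported in the interior of a small disc $O$, and $\mathsf v$ is a parallel section of $\mathcal V$ over $O$.

Take a small, positively oriented triangle $\triangle\subset O$, and a polygon $\eta$ from $o$ to one of its corners. Transport $\mathsf v$ back along $\eta$ to a vector $\mathsf v_0\in\g$, which is fixed by the centraliser of $\rho$. The map $y\rho y^{-1}\mapsto\Ad(y)\mathsf v_0$ is then well defined on the orbit of $\rho$. Extending and averaging it gives a smooth equivariant map $\mathsf V:G^{2g}\to\g$ with $\mathsf V(\rho)=\mathsf v_0$. Let $\operatorname{pr}$ be the orthogonal projection of matrices onto $\g$. On the graph formed by the bouquet, $\eta$ and $\partial\triangle$, define
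\[
\phi:=\Big\langle\mathsf V(\hol(U)),\ \operatorname{pr}U(\eta\,\partial\triangle\,\eta^{-1})\Big\rangle,
\]
and let $\Psi$ be the corresponding observable.

For a flat connection, the second argument is $\operatorname{pr}1=0$. Hence $\bar\Psi=0$, and the charges of the edges of the bouquet and of $\eta$ vanish. At $A$, each side of $\triangle$ has charge $\mathsf v$. Let $\kappa(x)$ be the probability that the displaced triangle contains $x$, where the displacements are small enough to preserve its orientation. For every $1$-form $\alpha$, Stokes' theorem gives
\[
\E_\zeta\oint_{\partial\triangle^\zeta}\alpha=\int\kappa\,d\alpha=\int\alpha\wedge d\kappa .
\]
Therefore $\xi_\Psi(A)=d\kappa\otimes\mathsf v$. In particular, $\kappa$ is smooth. It is also non-negative, compactly supported and not identically zero.

We may translate and shrink $\triangle$ together with the law of its displacements. After normalisation, the resulting functions $\kappa$ form an approximate identity. Convolving $\chi$ with it and passing to Riemann sums, we approximate $\chi$ in $C^1$ by finite linear combinations of these functions. This proves the claim.

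\step{Step (iii): Patching.}

If $\bar\Psi=0$, then $\xi_\Psi=\xi_\Psi^\perp$ on $\Mo$. By~\eqref{eq:hodge}, the function
\[
\|\xi^\perp_{\Phi_0}-\xi_\Psi\|^2=\|\xi_{\Phi_0-\Psi}\|^2-|\nabla f|^2
\]
is continuous there. By Step~(ii), we can thus cover $\mathcal K$ by finitely many open sets $\mathcal U_i\subset\Mo$ and find $\Psi_i\in\A$ such that $\bar\Psi_i=0$ and $\|\xi^\perp_{\Phi_0}-\xi_{\Psi_i}\|\le\varepsilon$ on $\mathcal U_i$.

Choose non-negative functions $k_i\in C_c^\infty(\mathcal U_i)$ with $\sum_ik_i\le1$, and with equality on $\mathcal K$. By Step~(i), there are $K_i\in\A$ with $\bar K_i=k_i$. Put
\[
\Phi:=\Phi_0-\sum_iK_i\Psi_i .
\]
Then $\bar\Phi=f$. The product rule gives $\xi_{K_i\Psi_i}=k_i\xi_{\Psi_i}$, because $\bar\Psi_i=0$. Since $\xi_{\Phi_0}$ vanishes outside $\mathcal K$, we obtain
\[
\xi_\Phi^\perp=\sum_ik_i\big(\xi^\perp_{\Phi_0}-\xi_{\Psi_i}\big).
\]
This has norm at most $\varepsilon$ everywhere on $\Mo$.\qed

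\subsection{Proof of Lemma~\ref{lem:cap}}

We regard $G^{2g}$ as a subset of a Euclidean space of matrices. This induces a quotient distance $\mathsf d$ on $\M$, and a quotient Riemannian metric on $\Mo$.

\step{Step (i): The quotient metric and the K\"ahler metric are uniformly equivalent.}

Let $f$ be smooth on $\Mo$, and let $\rho\in R^\circ$. Near the orbit of $\rho$, extend the lift of $f$ to an invariant function on $G^{2g}$ that is constant on the normal fibres of $R^\circ$. Cut it off, and form the corresponding observable $\Phi$ on a fixed smeared bouquet. Its charges at $\rho$ are bounded by a constant times the quotient norm of $df$. By~\eqref{eq:hodge}, the same is true of $|\nabla f|\le\|\xi_\Phi\|$. This gives one inequality between the metrics.

Conversely, a tangent vector to $R^\circ$ at $\rho$ is a cocycle $c:\pi_1(\Sigma,o)\to\g$. The norm $|c(\gamma)|$ is at most the word length of $\gamma$ times the norm of the tangent vector. Fix a smooth, compactly supported function $\chi$ on the universal cover of $\Sigma$ whose translates sum to one. The form
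\[
d\sum_{\gamma\in\pi_1(\Sigma,o)}\chi(\gamma^{-1}\cdot)\,c(\gamma)
\]
descends to a closed form that represents the class of $c$. Only a fixed finite set of terms contributes on a fundamental domain. The $L^2$ norm of this form is therefore bounded by a constant times the norm of the tangent vector. The harmonic representative has no larger norm, which gives the other inequality.

\step{Step (ii): The volume near $\mathcal S$.}

We use two standard bounds for a semialgebraic family of subsets of a fixed compact set, all of dimension at most $k$~\cite[Chapter~5]{YC}. For $r\le1$, each member can be covered by $Cr^{-k}$ balls of radius $r$. Moreover, its intersection with any ball of radius $r$ has $k$-dimensional Hausdorff measure at most $Cr^k$.

The sets $R$ and $R\setminus R^\circ$ are compact and semialgebraic. A semialgebraic subset of $R$ that meets each orbit at most once is mapped continuously and injectively into $\M$. By fact~(c), it has dimension at most $D$. If it lies in $R\setminus R^\circ$, then it has dimension at most $D-2$.

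For $\rho\in R$ and $r\le1$, consider the orbits in $R$ that meet the closed ball of radius $r$ around $\rho$. Let $Y_{\rho,r}$ consist of the lexicographically smallest point of each such orbit within that ball. These sets form a semialgebraic family of dimension at most $D$. The image of $Y_{\rho,r}$ in $\M$ is the closed $\mathsf d$-ball of radius $r$ around the class of $\rho$. By Step~(i) and the area formula, the part of this ball in $\Mo$ has volume at most $Cr^D$. In particular, the total volume of $\Mo$ is finite.

Similarly, the lexicographically smallest points of the orbits in $R\setminus R^\circ$ form a semialgebraic set of dimension at most $D-2$. Thus $\mathcal S$ can be covered by $Cr^{2-D}$ balls of radius $r$. Combining the two bounds, we obtain
\begin{equation}\label{eq:tube}
\nu\big(\mathsf d(\cdot,\mathcal S)\le r\big)\le Cr^2 .
\end{equation}

\step{Step (iii): Cutting off the singular set.}

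For $r<1/2$, let
\[
\kappa_r:=\min\bigg\{1,\ \frac{\log_+\big(\mathsf d(\cdot,\mathcal S)/r^2\big)}{\log(1/r)}\bigg\}.
\]
This is a Lipschitz function with compact support in $\Mo$, and $\kappa_r\to1$ pointwise as $r\to0$. By Step~(i), \eqref{eq:tube} and a dyadic decomposition,
\[
\int|\nabla\kappa_r|^2d\nu\le\frac C{\log^2(1/r)}\int_{\{r^2\le\mathsf d(\cdot,\mathcal S)\le r\}}\frac{d\nu}{\mathsf d(\cdot,\mathcal S)^2}\le\frac C{\log(1/r)} .
\]
Let $f\in L^2(\nu)$ have a square integrable distributional gradient. If $f$ is bounded, then $\kappa_rf\to f$ in the Sobolev norm, and each $\kappa_rf$ can be mollified in charts. Hence $f$ lies in the domain of $\En$. The general case follows by truncation, and the reverse inclusion is immediate.\qed

\end{document}
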